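\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Aut}{Aut}
\begin{document}

\title[Vector fields on smooth surfaces of general type]{A quadratic bound for smooth surfaces of general type with vector fields.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper shows that a smooth minimal surface of general type $X$ in characteristic $p$ has no nontrivial global vector fields if $p\geq 14\sqrt{K_X^2}+400$. In this range the moduli stack of smooth canonically polarized surfaces is therefore Deligne-Mumford. Examples show that the order of the bound is optimal: the least value of $K_X^2$ for a smooth canonically polarized surface with a nontrivial vector field grows like $p^2$.
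\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to determine how large $K_X^2$ must be, in terms of the characteristic $p$, before a smooth canonically polarized surface $X$ can have a nontrivial global vector field.

The automorphism scheme of such a surface is finite, and its Lie algebra is $H^0(X,T_X)$. Vector fields are thus exactly what prevents $\Aut(X)$ from being smooth and the moduli stack from being Deligne-Mumford. They do occur in positive characteristic \cite{Ku81,La83,Ru84,SB96}.

Tziolas showed by a noneffective argument that they do not occur when $p$ is large with respect to the invariants of $X$ \cite{Tz15}. In \cite{Tz17} he proved that if $X$ has a nontrivial vector field and
\[
K_X^2<\min\left\{\frac12\sqrt[3]{\frac{p-3}{2}},\frac{p-3}{3960}\right\},
\]
then $X$ is unirational and $|\pi_1(X)|\leq 2$. For fields of multiplicative type, $K_X^2<(p-3)/156$ suffices. He asked there for an explicit bound that implies the smoothness of $\Aut(X)$. In \cite{Tz20a} he allowed rational double points and obtained $\pi_1(X)=\{1\}$ in a range of the same order, and in \cite{Tz20b} he excluded $\mu_p$-actions when $\ln p>9!\,e^{7K_X^2}$.

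Our main result answers this question, for all smooth minimal surfaces of general type.

\begin{theorem}\label{main}
Let $X$ be a smooth minimal surface of general type over an algebraically closed field of characteristic $p>0$. Suppose that
\[
p\geq 14\sqrt{K_X^2}+400.
\]
Then $H^0(X,T_X)=0$. Equivalently, $\Aut(X)$ is smooth.
\end{theorem}

So for $p>400$ a vector field forces $K_X^2>(p-400)^2/196$. The next theorem shows that the exponent $2$ is the right one, for both types of vector fields.

\begin{theorem}\label{examples}
Let $k$ be an algebraically closed field of characteristic $p$.
\begin{enumerate}
\item If $p\geq5$, there is a smooth surface $X$ over $k$ with $K_X$ ample, $K_X^2=3(p+1)(p-3)$ and $\alpha_p\subset\Aut(X)$. It maps onto a curve of genus two.
\item If $p\geq 53$, there is a smooth minimal surface of general type $X$ over $k$ with $K_X^2\leq p^2/3$ and $\mu_p\subset\Aut(X)$.
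\end{enumerate}
\end{theorem}

The surfaces in (1) are not unirational and have infinite fundamental group. Hence even the weaker conclusions of \cite{Tz17} do not hold beyond a quadratic range.

An algebraic stack with unramified diagonal is Deligne-Mumford. Theorem~\ref{main} therefore has the following consequence, which needs no assumption on the fundamental group.

\begin{corollary}
Over a field of characteristic $p\geq14\sqrt{\lambda}+400$, the moduli stack of smooth canonically polarized surfaces with $K^2=\lambda$ is Deligne-Mumford.
\end{corollary}

For $p\geq7$, vector fields lift to the minimal resolution of a rational double point unless it is of type $A_n$ with $p\mid n+1$ \cite[Theorem 1.1]{Hi19}. This gives a statement about singular surfaces too.

\begin{corollary}
Let $X$ be a projective surface with rational double points and $K_X$ ample, and suppose that $p\geq14\sqrt{K_X^2}+400$. If $\Aut(X)$ is not smooth, then $X$ has a point of type $A_n$ with $p\mid n+1$.
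\end{corollary}

Two comments on these statements are in order.

First, the singular points in the last corollary are a real exception. The Frobenius pullback of a Lefschetz fibration has $A_{p-1}$ points and vector fields \cite{ST26}, and its $K^2$ grows only linearly with $p$.

Second, the order of growth is determined here, but the best constant is not. For minimal surfaces the least possible value of $K_X^2/p^2$ lies asymptotically between $1/196$ and $1/3$. Theorem~\ref{main} also gives no information for $p\leq 400$.

The paper is arranged as follows. Sections~\ref{notation} and~\ref{prep} contain the notation and results on invariant curves and pluricanonical systems. Section~\ref{setup} explains the method. Section~\ref{quotient} constructs a second vector field, on the quotient of $X$ by the first. Theorem~\ref{main} is the combination of Theorems~\ref{additive} and~\ref{multiplicative}, which treat the additive and the multiplicative case. Theorem~\ref{examples} is proved in Section~\ref{sec-examples}.

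\section{Notation and terminology.}\label{notation}

Until Section~\ref{sec-examples}, $X$ is a smooth minimal surface of general type over an algebraically closed field $k$ of characteristic $p\geq5$, with $H^0(X,T_X)\neq0$. After a field extension we may assume that $k$ is uncountable. Put $K=K_X$ and $F=k(X)$. The \emph{degree} of $\varphi\in F$ is $\deg\varphi=K\cdot(\varphi)_\infty$.

There is a global vector field $D\neq0$ with $D^p=\epsilon D$, where $\epsilon=0$ (\emph{additive type}) or $\epsilon=1$ (\emph{multiplicative type}) \cite{RS76}. The zeros of $D$ are its \emph{fixed points}, and $\Delta$ is the divisorial part of its zero scheme. A curve $C$ is \emph{invariant} if $D(I_C)\subset I_C$.

Let $F_1\subset F$ be the kernel of $D$. Both extensions $F^p\subset F_1\subset F$ have degree $p$. The quotient of $X$ by $D$ is $\pi\colon X\to Y$, where $\cO_Y=\cO_X\cap F_1$.

Put $L=K+\Delta$. Contraction with $D$ identifies $\cO_X(L)$ with the saturated subsheaf of $\Omega_X$ formed by the $1$-forms that annihilate $D$. Generically it is spanned by $dy$, for any $y\in F_1\setminus F^p$. Define
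\[
W_m=H^0(X,mL)\cap F_1\,(dy)^m.
\]
This does not depend on $y$, because $F_1=F^p(y)$.

The following known results will be used, together with the Hodge index inequality $C^2\leq(K\cdot C)^2/K^2$.
\begin{enumerate}
\item[(E)] $H^1(X,-K)=0$, and $|5K|$ defines a birational map \cite{Ek88}.
\item[(T)] A regular, geometrically integral projective curve of arithmetic genus less than $(p-1)/2$ over a field of characteristic $p$ is smooth \cite{Ta52}.
\item[(B)] If a rank two bundle on $X$ has $c_1^2>4c_2$, then it or one of its iterated Frobenius pullbacks is not slope semistable with respect to $K$ \cite{SB91}, \cite[Theorem 3.2]{Lan04}.
\item[(H)] For a derivation $\partial$ of a field of characteristic $p$ one has \cite{Ho55}
\[
(a\partial)^p=a^p\partial^p+(a\partial)^{p-1}(a)\,\partial,\qquad
\partial^{p-1}(f^{p-1}\partial f)=f^{p-1}\partial^pf-(\partial f)^p.
\]
\end{enumerate}
If $\partial^p=\epsilon\partial$, put $T_\partial=\partial^{p-1}-\epsilon$. This operator is linear over $\ker\partial$, and
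\begin{equation}\label{trace}
T_\partial\partial=\partial T_\partial=0,\qquad T_\partial(f^{p-1}\partial f)=-(\partial f)^p.
\end{equation}

\section{Preparatory results.}\label{prep}

The first two lemmas are standard; compare \cite{RS76} and \cite[Section 3]{Tz17}.

\begin{lemma}\label{integral}
Let $\partial$ be a derivation of a domain $A$ of characteristic $p$, with $\partial^p\in\mathrm{Frac}(A)\,\partial$. Suppose that $\partial z$ is a unit for some $z\in A$. Then every $y_0\in A$ is congruent modulo $z$ to an element killed by $\partial$.
\end{lemma}

\begin{proof}
Put $\partial'=(\partial z)^{-1}\partial$. By (H), $\partial'^p$ is a multiple of $\partial'$. It kills $z$, so it is zero. Take $y=\sum_{j<p}(-z)^j\partial'^j(y_0)/j!$.
\end{proof}

Apply the lemma to $D$ divided by a local equation of $\Delta$. It follows that at all but finitely many points of $X$, including all nonfixed points, there are local parameters $z,y$ with $y\in\cO_Y$. Then $dy$ generates $\cO_X(L)$, and $\hat\cO_Y=k[[z^p,y]]$. Such parameters exist also at a general point of any prime divisor on any normal model of $F$.

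\begin{lemma}\label{branch}
Let $C$ be an integral curve on a smooth projective surface. Let $Q$ be a point of its normalization $C^\nu$ over $P\in C$, and let $\mu$ be the multiplicity of the corresponding branch. Then $2p_a(C)\geq\mu(\mu-1)$, and the following hold.
\begin{enumerate}
\item Let $\partial$ be a vector field near $P$ that preserves $C$. If $\mu<p$, then $\ord_Q(\partial|_C)\geq1-\mu$. If moreover $\partial$ vanishes at $P$, then $\ord_Q(\partial|_C)\geq1$.
\item Let $z,y$ be local parameters at $P$. If $\mu\geq2$ and $y|_C$ is an $n$-th power in $k(C)$, then $2p_a(C)\geq n-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Blowing up $P$ lowers the $\delta$-invariant of the branch by $\mu(\mu-1)/2$. This gives the first assertion. By induction it also gives $2\delta\geq(a-1)(b-1)$, where $a,b$ are the orders of $z,y$ at $Q$. In (2) we have $a\geq2$ and $b\geq n$.

For (1), take a local function $f$ of order $\mu$ at $Q$. Then $\partial f$ has order $\mu-1+\ord_Q(\partial|_C)$. This is at least $0$, and it is at least $\mu$ if $\partial f$ vanishes at $P$.
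\end{proof}

\begin{proposition}\label{small}
There are at most countably many invariant integral curves $C\subset X$ with $C\cdot(K+C)<p-3$.
\end{proposition}

\begin{proof}
Let $C\not\subset\Delta$ be such a curve, so that $2p_a(C)<p-1$. At a nonfixed point the parameter $y\in\cO_Y$ restricts to a $p$-th power on $C$. By Lemma~\ref{branch}(2) all branches there are smooth. By Lemma~\ref{branch}(1), $D|_C$ is then a regular nonzero vector field on $C^\nu$. Hence $C^\nu$ has genus at most one.

Suppose there are uncountably many such curves. Then some smooth locally closed curve in the Hilbert scheme parametrizes a family $\mathcal C$ of them. The map $\mathcal C\to X$ is dominant and separable, because a nonzero tangent vector to the base gives a nonzero section of $\cO_C(C)$. By (T) the normalization of the generic fiber is smooth, so its genus is at most one. Thus $X$ is separably dominated by a ruled or elliptic surface, which is impossible.
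\end{proof}

The next proposition applies the method of Reider and Beltrametti--Sommese \cite{Re88,BS91} to the orbits of $D$. Frobenius pullbacks are handled as in \cite{SB91}.

\begin{proposition}\label{reider}
Suppose that $p>90$, $m\geq4$ and $m(m-3)K^2\geq10p$. Then
\begin{enumerate}
\item the ratios of elements of $W_m$ generate the field $F_1$;
\item $(p-1)K\cdot\Delta\leq2mK^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $X^\circ$ be the set of nonfixed closed points that lie on none of the curves of Proposition~\ref{small}. For $P\in X^\circ$ let $Z_P=\pi^{-1}(\pi(P))$, which is the scheme $y=z^p=0$. Let $Z_0\subset Y$ be a subscheme of length two supported in $\pi(X^\circ)$, and put $Z=\pi^{-1}(Z_0)$. Then $\cO_Z$ is an extension of two sheaves of the form $\cO_{Z_P}$. The main point is to show that
\begin{equation}\label{onto}
H^0(X,mK)\longrightarrow H^0(Z,mK|_Z)\quad\text{is surjective.}
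\end{equation}

Suppose that it is not. Choose a minimal subscheme $Z'\subset Z$ for which surjectivity fails, and let $\ell\leq2p$ be its length. Put $a=m-1$ and $N=aK$. By minimality, a nonzero functional on $H^0(Z',mK|_{Z'})$ that kills the global sections generates the dual module. Serre's construction therefore gives a locally free extension
\[
0\to\cO_X\to\mathcal E\to I_{Z'}(N)\to0.
\]
Since $N^2\geq10p$, we have $c_1^2-4c_2=N^2-4\ell\geq N^2/5\geq K^2$.

\textbf{Step 1.} The bundle $\mathcal E$ is not semistable with respect to $K$.

By (E) there are $s,s'\in H^0(X,5K)$ with $D(s'/s)\neq0$. The section $s^2D(s'/s)$ of $10K$ vanishes on $\Delta$, so $K\cdot L\leq11K^2$. An invertible subsheaf of $\Omega_X$ either lies in $\cO_X(L)$ or is mapped injectively to $\cO_X$ by $D$. In both cases its $K$-degree is at most $11K^2$.

Suppose that $\mathcal E$ is semistable. By (B) there is a first Frobenius pullback that is not. Let $\cO_X(A)$ be its maximal destabilizing subsheaf, and write the quotient as $I\otimes\cO_X(B)$, with $I$ an ideal of finite colength. Then $K\cdot(A-B)>0$ and $(A-B)^2\geq p^2(c_1^2-4c_2)\geq p^2K^2$. Hence $K\cdot(A-B)\geq pK^2$. The subsheaf does not descend along Frobenius, so the canonical connection gives a nonzero map $\cO_X(A-B)\to\Omega_X$. This forces $p\leq11$, a contradiction.

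\textbf{Step 2.} The maximal destabilizing subsheaf of $\mathcal E$ has positive degree, so it injects into $I_{Z'}(N)$. It is therefore $\cO_X(N-C)$ for an effective divisor $C=\sum n_iC_i$ containing $Z'$. Moreover $2N\cdot C<N^2$ and $(N-C)\cdot C\leq\ell$. Put $d=N\cdot C$ and $t=d/N^2<1/2$. The Hodge index inequality gives
\begin{equation}\label{hodge}
(1-t)d\leq\ell\leq2p,\qquad C_i\cdot(K+C_i)\leq(t+1/a)\,N\cdot C_i.
\end{equation}
With $\beta=1-3/p$, we claim that
\begin{equation}\label{length}
\beta\ell\leq2(t+1/a)d.
\end{equation}
If some $C_i$ meeting $Z'$ is invariant, then $p-3\leq(t+1/a)d$ by the choice of $X^\circ$, and \eqref{length} follows.

Otherwise let $P\in Z'$, and let $f$ be a local equation of a component $C_i$ through $P$. The functions $Df$ define a nonzero section of $\cO_{C_i}(C_i)$, so $(f,Df)$ has colength at most $C_i^2$. In particular $C_i^2\geq0$, and hence $K\cdot C_i\geq1$. If $C_i\cap Z_P$ has length $j$, then $f\in(y,z^j)$ and $Df\in(y,z^{j-1})$. Therefore
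\[
j\leq C_i^2+1\leq C_i\cdot(K+C_i).
\]
Summing with multiplicities shows that $C\cap Z_P$ has length at most $(t+1/a)d$. Hence $\ell\leq2(t+1/a)d$, and \eqref{length} holds again.

\textbf{Step 3.} By \eqref{hodge} and \eqref{length}, $d>0$ and $\beta(1-t)\leq2(t+1/a)$. Thus $t\geq(\beta-2/a)/(2+\beta)$. The function $t(1-t)$ increases on $[0,1/2]$, so
\[
2p\geq t(1-t)a^2K^2\geq\frac{2m(\beta a-2)}{(2+\beta)^2}K^2.
\]
Since $a\geq3$ and $p>90$, we have $\beta a-2\geq(3\beta-2)(a-2)>\frac9{10}(m-3)$. It follows that $2p>m(m-3)K^2/5\geq2p$. This contradiction proves \eqref{onto}.

\textbf{Step 4.} The rule $f\,(dy)^m\mapsto T_D(f)\,(dy)^m$ maps $H^0(X,mL)$ to $W_m$. At a nonfixed point the $\cO_Y$-linear map $T_D\colon\cO_X\to\cO_Y$ is surjective, because $T_D(z^{p-1})$ is a unit. As $Z$ is disjoint from $\Delta$, \eqref{onto} shows that $W_m$ maps onto $\cO_{Z_0}(dy)^m$. So the rational map on $Y$ defined by $W_m$ is injective and immersive outside countably many curves. It is therefore birational, which is (1).

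By \eqref{onto} there are $p$ sections of $mK$ that restrict to $1,z,\dots,z^{p-1}$ on some $Z_P$, in a local trivialization. Their Wronskian with respect to $D$ is a section of $pmK$ that does not vanish at $P$. Replacing a derivation $\partial$ by $h\partial$ multiplies this Wronskian by $h^{\binom p2}$. Hence it vanishes on $\binom p2\Delta$. Intersecting with $K$ gives (2).
\end{proof}

\section{Set up and method of the proof.}\label{setup}

As in \cite{Tz17}, invariant curves will be produced by linear algebra, and their genus will be compared with $p$. A pencil invariant under $D$ need only have genus of order $p$, as in Proposition~\ref{small}. This alone can give at best a linear bound.

The new ingredient is that the smoothness of $X$ produces a second derivation $v$, defined on $Y$. A pencil invariant under both $D$ and $v$ has genus of order at least $p^2$. On the other hand $v$ acts on $W_m$, and we show that the absence of such a pencil of small degree is incompatible with Proposition~\ref{reider}(1).

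Write $\kappa=\sqrt{K^2}$ and $p=14\kappa+q$. The hypothesis of Theorem~\ref{main} is
\begin{equation}\label{hyp}
q\geq400,
\end{equation}
and we must show that it contradicts the existence of $D$. Whenever \eqref{hyp} is assumed, $m$ denotes the least integer $\geq4$ with $m(m-3)K^2\geq10p$, and $r=K\cdot L/K^2$. By the minimality of $m$,
\begin{equation}\label{minimal}
(m-1)(m-4)K^2<10p.
\end{equation}
Hence $(m-\frac52)^2\kappa^2\leq\frac94\kappa^2+140\kappa+10q\leq(\frac32\kappa+\sqrt{10q})^2$, and so
\begin{equation}\label{mbound}
m\kappa\leq4\kappa+\sqrt{10q}\leq4\kappa+q/6.
\end{equation}
Proposition~\ref{reider}(2) now gives
\begin{equation}\label{rbound}
r\leq1+\frac{2m}{p-1}\leq1+\frac{8+2\sqrt{10q}}{q+13}\leq\frac43.
\end{equation}

\section{A vector field on the quotient.}\label{quotient}

\begin{proposition}\label{second}
There is a $k$-derivation $v$ of $F_1$ with the following properties.
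\begin{enumerate}
\item $v(f^p)=(Df)^p$ for every $f\in F$, and $v^p=\epsilon v$.
\item $v$ preserves $\cO_Y$ outside $\pi(\Delta)$.
\item The Lie derivative along $v$ preserves every $W_m$, and satisfies $v^p=\epsilon v$ there.
\end{enumerate}
\end{proposition}

\begin{proof}
Call a derivation $w\colon F_1\to F$ a \emph{lift} if $w(f^p)=(Df)^p$ for all $f\in F$. A derivation $u\colon F_1\to F$ that kills $F^p$ is the same thing as a rational section $dg\mapsto u(g)$ of $\cO_X(-L)$. In codimension one $\cO_X(L)$ is generated by a form $dy$ with $y\in\cO_Y$. So for a divisor $G$, we have $u(\cO_Y)\subset\cO_X(G)$ if and only if $u$ is a section of $\cO_X(G-L)$.

\textbf{Step 1.} Regular lifts exist locally.

Let $\operatorname{Spec}A\subset X$ be an affine open set. Since $A$ is smooth, it lifts to a smooth algebra $\tilde A$ over the Witt vectors of length two, and $D$ lifts to a derivation $\tilde D$ of this algebra. Given $y\in A\cap F_1$, choose a preimage $\tilde y\in\tilde A$ and write $\tilde D\tilde y=pb$ with $b\in A$. Another choice of $\tilde y$ changes $b$ by an element of $D(A)$. By \eqref{trace}, $w(y)=-T_D(b)$ is well defined. It is a derivation $A\cap F_1\to A$, because $T_D$ is $F_1$-linear. For $y=f^p$ we may take $b=f^{p-1}Df$, and \eqref{trace} gives $w(f^p)=(Df)^p$.

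\textbf{Step 2.} There is a decomposition $L=M+R$, with $0\leq R\leq\Delta$, such that
\begin{equation}\label{decomposition}
H^1(X,-M)=0,\qquad H^0(X\setminus R,jM)=H^0(X,jM)\quad\text{for } j\geq0.
\end{equation}
This is a variant of the integral Zariski decomposition used in \cite{En21}. Start with $M=K$, for which the vanishing is (E). As long as $L-M$ has a component $C$ with $M\cdot C>0$, replace $M$ by $M+C$. The vanishing persists because $H^0(C,-M|_C)=0$. When the process stops, $M\cdot C\leq0$ for every component $C$ of $R=L-M$.

The intersection matrix of these components is negative definite. Otherwise the Perron--Frobenius theorem gives a nonzero nef effective $\mathbb R$-divisor $G$ supported on $R$, and then $0\geq M\cdot G\geq K\cdot G>0$. Now suppose that a section of $jM$ on $X\setminus R$ has polar divisor $G\neq0$. Its zero divisor has no component in common with $G$, so $0\leq(jM+G)\cdot G\leq G^2<0$. This contradiction proves \eqref{decomposition}.

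\textbf{Step 3.} The differences of the local lifts form a $1$-cocycle with values in $\cO_X(-L)\subset\cO_X(R-L)=\cO_X(-M)$. By \eqref{decomposition} there is a global lift $v$ with $v(\cO_Y)\subset\cO_X(R)\subset\cO_X(\Delta)$.

Since $D$ vanishes on $\Delta$, it preserves $\cO_X(\Delta)$. Hence $D\circ v$ is a derivation $\cO_Y\to\cO_X(\Delta)$ that kills $F^p$. It is thus a global section of $\cO_X(-K)$, and it is zero. So $v(F_1)\subset F_1$, and $v$ preserves $\cO_Y$ away from $R$. This proves (2).

The derivation $v^p-\epsilon v$ kills $F^p$, so it is a section $\sigma$ of $-M$ on $X\setminus R$. Then $\sigma^jH^0(X,jM)\subset H^0(X\setminus R,\cO_X)=k$ for all $j\geq 1$. Since $M$ is big, $\sigma=0$. This proves (1).

Finally, $v$ preserves $F^p$, so it acts on $\Omega_{F_1/F^p}=F_1\,dy$ by
\[
v(f\,dg)=v(f)\,dg+f\,d(vg).
\]
This extends to a derivation of the algebra $\bigoplus_mF_1(dy)^m$. The relation $v^p=\epsilon v$ holds on the generators $f$ and $dg$, and hence everywhere. At a general point of a prime divisor not in $R$, choose $y\in\cO_Y$ such that $dy$ generates $\cO_X(L)$. There $vy\in\cO_Y$, so $d(vy)\in\cO_X(L)$. It follows that $v(W_m)$ is regular on $X\setminus R$. By \eqref{decomposition} it is regular on $X$, which proves (3).
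\end{proof}

\begin{proposition}\label{pencil}
Let $\varphi\in F_1$ be nonconstant with $v\varphi=0$, and put $d=\deg\varphi$. Then
\[
d+d^2/K^2\geq p(p-3).
\]
\end{proposition}

\begin{proof}
Resolve $\varphi$ by point blow ups $X'\to X$, and let $X'\to B\to\PP^1$ be the Stein factorization. A very general fiber $C'$ over $B$ is integral \cite[Corollary 7.3]{Ba01}. Let $C$ be its image in $X$, and let $n$ be the degree of $B\to\PP^1$. Then $C^2\geq0$, $K\cdot C\geq1$, $d=nK\cdot C$ and $d^2/K^2\geq n^2C^2$.

\textbf{Case 1.} Suppose that $D$ does not kill $k(B)$. Then $\varphi=b^p$ with $b\in k(B)$. Since $(Db)^p=v\varphi=0$, $b$ is again a $p$-th power in $k(B)$. Hence $d\geq n\geq p^2$.

\textbf{Case 2.} Suppose that $D$ kills $k(B)$ but $v$ does not. Then $p\mid n$ and $C$ is invariant. The assertion follows from Proposition~\ref{small}.

\textbf{Case 3.} Suppose that both $D$ and $v$ kill $k(B)$. It suffices to prove that $C\cdot(K+C)\geq p(p-3)$. Assume the contrary, that is, $2p_a(C)<(p-1)(p-2)$. Then every branch of $C$ or $C'$ has multiplicity at most $p-2$.

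At its generic point $C$ is defined by an element of $k(B)$. So $D$ induces a nonzero derivation of $k(C)$, and $v$ induces a derivation of $k(\pi(C))=k(C)^p$. The latter is $f^p\mapsto(Df)^p$. A function killed by both $D$ and $v$ therefore restricts to a $p^2$-th power on $C$.

Let $P\in C$ be a nonfixed point, with parameters $z$ and $y\in\cO_{Y,P}$. Since $v(z^p)=(Dz)^p$ is a unit, Lemma~\ref{integral} applied to $v$ lets us assume that $vy=0$. By Lemma~\ref{branch}(2) with exponent $p^2$, all branches of $C$ at $P$ are smooth. By Lemma~\ref{branch}(1), $D|_C$ is regular on $C^\nu$ and vanishes over every fixed point. In particular $C^\nu$ has genus at most one, and the zeros of $D|_C$ have order at most two.

Since $X$ is of general type, $p_a(C')\geq2$, so $C'$ is singular. Hence $X'\to B$ fails to be smooth along some prime divisor $\Gamma$ that dominates $B$. The map $\Gamma\to B$ is inseparable, because a regular curve is smooth at every point with separable residue field. Also, $C^\nu\to C'$ is bijective. Indeed, after a suitable purely inseparable base change, the normalization of $X'$ has smooth general fibers and is homeomorphic to $X'$.

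Let $P'\in\Gamma\cap C'$, let $Q\in C^\nu$ be the point over it, and let $h$ be a local equation of $\Gamma$ at $P'$. By the previous paragraph $\ord_Qh\geq p$. The branch of $C$ at $Q$ is singular, since its strict transform is. So $Q$ lies over a fixed point, and $D|_C$ vanishes at $Q$. It follows inductively that $D$ lifts near the center of $Q$ on each of the blow ups, and vanishes at that center. Thus $D$ is regular near $P'$ and vanishes at $P'$. Letting $C'$ vary, we see that $D$ vanishes along $\Gamma$.

Consequently $D/h$ is regular at $P'$ and preserves $C'$. Its restriction has order at most $2-p$ at $Q$. But by Lemma~\ref{branch}(1) this order is at least $3-p$, a contradiction.
\end{proof}

\begin{corollary}\label{constant}
Assume \eqref{hyp}. If $\varphi\in F_1$ is killed by $v$ and is a ratio of two sections of $jL$ with $j\leq3m+1$, then $\varphi$ is constant.
\end{corollary}

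\begin{proof}
Put $\nu=(3m+1)r$, so that $\deg\varphi\leq\nu K^2$. By \eqref{mbound} we have $2m\leq8+q/3$ and $(3m+1)\kappa\leq13\kappa+q/2\leq p-1$. Then \eqref{rbound} gives
\[
(\nu+\tfrac12)\kappa\leq\tfrac{27}2\kappa+\tfrac12q+2m\leq\tfrac{27}2\kappa+\tfrac56q+8<p-2.
\]
Hence $\nu(\nu+1)K^2<(p-2)^2\leq p(p-3)$, and Proposition~\ref{pencil} applies.
\end{proof}

\section{Vector fields of additive type.}

\begin{theorem}\label{additive}
If $D^p=0$, then $p<14\sqrt{K^2}+400$.
\end{theorem}

\begin{proof}
Assume \eqref{hyp}. The operator $v$ on $W_m$ satisfies $v^p=0$, and its kernel is one dimensional by Corollary~\ref{constant}. So $W_m$ has a basis $s_0,\dots,s_n$, with $n<p$, such that $vs_0=0$ and $vs_j=s_{j-1}$. By Proposition~\ref{reider} the functions $f_j=s_j/s_0$ generate $F_1$. Put $x=f_1$, so that $vx=1$.

We show by induction that $f_j$ is a polynomial of degree $j$ in $x$. Suppose this is known for $f_0,\dots,f_j$, where $1\leq j<n$. Since $j+1<p$, there is a polynomial $G$ of degree $j+1$ with $G'(x)=f_j$. Then $\varphi=f_{j+1}-G(x)$ is killed by $v$. As $G(x)$ is a linear combination of $f_0,\dots,f_j$ and $f_1f_j$, we have $s_0^2\varphi\in H^0(X,2mL)$. By Corollary~\ref{constant} $\varphi$ is constant, which completes the induction.

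Thus $F_1=k(x)$. This is absurd, since $F_1$ has transcendence degree two.
\end{proof}

\section{Vector fields of multiplicative type.}

\begin{theorem}\label{multiplicative}
If $D^p=D$, then $p<14\sqrt{K^2}+400$.
\end{theorem}

\begin{proof}
Assume \eqref{hyp}. Since $v^p=v$, the space $W_m$ has a basis $s_0,\dots,s_n$ of eigenvectors. The functions $x_i=s_i/s_0$ generate $F_1$. Let $\bar Y\subset\PP^n$ be the image of the corresponding rational map, and let $e$ be its degree. The map $X\dashrightarrow\bar Y$ has degree $p$, so the moving part of the linear system on $X$ has self-intersection at least $pe$. By the Hodge index inequality,
\begin{equation}\label{ebound}
e\leq m^2r^2K^2/p.
\end{equation}

The forms $\theta_i=dx_i/x_i\in F_1\,dy$ are killed by $v$, since $vx_i/x_i$ is constant. They are not all zero, because $F_1\neq F^p$. Say $\theta=\theta_1\neq0$. Both $s_0s_1s_i\theta_i$ and $s_0s_1s_i\theta$ are regular sections of $(3m+1)L$. By Corollary~\ref{constant}, $\theta_i=c_i\theta$ with $c_i\in k$.

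Define a derivation $\xi$ of $F_1$ by $dg=\xi(g)\theta$. Its kernel is $F^p$, and $\xi x_i=c_ix_i$. Hence $\xi$ preserves $\cO_{\bar Y}$. Moreover $\xi^p=\xi$, because $F_1=F^p(x_1)$ and $\xi x_1=x_1$. We will show that $\xi$ has more poles on the normalization $\hat Y$ of $\bar Y$ than the degree of $\bar Y$ allows.

Let $H$ be the hyperplane class on $\hat Y$. A general projection maps $\bar Y$ finitely and birationally onto a surface $Y'\subset\PP^3$ of degree $e$. (If $n=2$, regard $\bar Y$ as a plane in $\PP^3$.) Let $\Sigma$ be the conductor divisor of $\hat Y\to Y'$, so that $K_{\hat Y}+\Sigma\sim(e-4)H$. A general hyperplane section is an integral curve in the smooth locus of $\hat Y$. Hence $(K_{\hat Y}+H)\cdot H\geq-2$, and
\begin{equation}\label{conductor}
\Sigma\cdot H\leq(e-1)(e-2).
\end{equation}

Let $E$ be a prime divisor of $\hat Y$. Choose an affine open subset of $Y'$ that meets the image of $E$. Let $A'\subset\bar A\subset\hat A$ be the coordinate rings of this set and of its preimages in $\bar Y$ and $\hat Y$. Choose $z\in\hat A$ such that $h=\xi z$ has the least possible order along $E$. Define $\Pi$ to be the Weil divisor whose coefficient at each $E$ is $-\ord_Eh$. Thus $\Pi$ is the divisor of poles minus the divisor of zeros of $\xi$.

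\begin{claim}
$\Sigma\geq(p-1)\Pi$.
\end{claim}

Let $g\in\hat A$ satisfy $g\hat A\subset A'$, and write $g=h\sum_{j<p}a_jz^j$ with $a_j\in F^p$. By \eqref{trace}, $T_\xi(hz^j)=0$ for $0\leq j<p-1$, and $T_\xi(hz^{p-1})=-h^p$. Therefore
\[
-a_jh^p=T_\xi(gz^{p-1-j})\in T_\xi(\bar A)\subset\hat A
\]
for every $j$. Hence $gh^{p-1}=\sum a_jh^pz^j$ lies in $\hat A$. This proves the claim.

\begin{claim}
$m\,\Pi\cdot H\geq e$.
\end{claim}

Work at a general point of the divisor over $E$ in the normalization of $\hat Y$ in $F$. By the remarks after Lemma~\ref{integral}, there is $y\in\cO_{\hat Y}$ such that $dy$ does not vanish there. Since $dy=(\xi y/h)\,dz$ and $\xi y/h$ is regular along $E$, the form $dz$ does not vanish along this divisor either. An element $s\in W_m$ is a regular symmetric differential on the projective surface $X$, so it is regular at our point. It follows that $s/(dz)^m\in F_1$ is regular along $E$.

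As $dz=h\theta$, we get $s/\theta^m\in H^0(\hat Y,m\Pi)$ for all $s\in W_m$. So $m\Pi-H$ is linearly equivalent to an effective divisor, and the claim follows.

The two claims and \eqref{conductor} give $(p-1)\lceil e/m\rceil\leq(e-1)(e-2)$. In particular
\begin{equation}\label{two}
p-1<me\qquad\text{and}\qquad p-1\leq(e-1)(e-2).
\end{equation}
We compare this with \eqref{ebound}, using \eqref{minimal}, \eqref{rbound} and $p-1>400$.

\textbf{Case 1.} If $m=4$, then $r\leq1.02$ and $K^2<p^2/196$. So $me<p/2$.

\textbf{Case 2.} If $5\leq m\leq25$, then $r\leq9/8$, and
\[
me\leq\frac{10r^2m^3}{(m-1)(m-4)}\leq10\cdot\frac{81}{64}\cdot\frac{125}4<400.
\]

\textbf{Case 3.} If $m\geq26$, then
\[
e\leq\frac{10r^2m^2}{(m-1)(m-4)}\leq10\cdot\frac{16}9\cdot\frac{26^2}{25\cdot22}<22,
\]
and so $(e-1)(e-2)\leq380$.

Each case contradicts \eqref{two}. This proves the theorem, and with it Theorem~\ref{main}.
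\end{proof}

\section{Surfaces with vector fields and small $K^2$.}\label{sec-examples}

This section proves Theorem~\ref{examples}. Now $k$ is any algebraically closed field of characteristic $p\geq5$.

\subsection{Examples of additive type.}
These are variants of the fibered surfaces of \cite{Ku81,La83,Ru84}. The difference is that the differential on the base is allowed to have simple zeros, so that the base can have genus two for every $p$.

Let $B$ be a double cover of a supersingular elliptic curve, branched at two points. The pullback of the invariant differential is locally exact and has two simple zeros. Write it as $db_i$ on an affine cover of $B$, with $b_i-b_j=c_{ij}^p$. Glue a $\PP^2$-bundle over $B$ with coordinates $(x_i:y:z)$ by the rule $x_i=x_j+c_{ij}z$. In this bundle consider the surface
\[
X_0\colon\quad x_i^p=y^{p-1}z+b_iz^p.
\]
Then $D=y\,\partial/\partial x_i$ is a nonzero global vector field on $X_0$, and $D^p=0$.

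Let $\Gamma_0\subset X_0$ be the integral curve $y=0$, and let $\Phi$ be a fiber over $B$. All fibers are integral, and $\Gamma_0\cdot\Phi=p$. Also $\Gamma_0^2=0$, since $y$ and $z$ have no common zero on $X_0$. By adjunction $K_{X_0}\equiv(p-3)\Gamma_0+2\Phi$, so $K_{X_0}^2=4p(p-3)$.

The surface $X_0$ is singular exactly at the two points where $y=0$ and $db_i=0$. After a translation of $x=x_i$, each has the equation $t^2=x^p-y^{p-1}$, where $t$ is a formal parameter on $B$. Put $n=(p-1)/2$. At each point blow up the ideal $(x,y)$ and normalize. The two charts are
\begin{align*}
&y=xy_1,\quad t=x^nt_1,\quad t_1^2=x-y_1^{p-1};\\
&x=yx_2,\quad t=y^nt_2,\quad t_2^2=yx_2^p-1.
\end{align*}
So the resulting surface $X$ is smooth. The field $D$ is regular on $X$: on the first chart $Dy_1=-y_1^2$ and $Dt_1=-ny_1t_1$, and on the second $Dx_2=1$ and $Dy=Dt_2=0$.

Let $E_1,E_2$ be the pullbacks of the exceptional lines of the two $(x,y)$-planes. Then $E_j^2=-2$, and $E_j$ has two components, each with intersection number $-1$ with $E_j$. The form $dx\wedge dy/t$ shows that $K_X$ is the pullback of $K_{X_0}$ minus $(n-1)(E_1+E_2)$. Hence
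\[
K_X^2=4p(p-3)-(p-3)^2=3(p+1)(p-3).
\]

Let $\Gamma,\Phi_1,\Phi_2$ be the strict transforms of $\Gamma_0$ and of the fibers through the singular points. The first chart gives $\Gamma\cdot E_j=2$, $\Phi_j\cdot E_j=p-1$, and
\[
K_X\equiv(p-3)\Gamma+\Phi_1+\Phi_2+(p-2)(E_1+E_2).
\]
The degree of $K_X$ is $6$ on $\Gamma$, $(p-3)(p+1)/2$ on $\Phi_j$, and $n-1$ on each component of $E_j$. Every other curve meets the support of this divisor. So $K_X$ is ample by Nakai's criterion, and Theorem~\ref{examples}(1) is proved.

\subsection{Examples of multiplicative type.}
On $\PP^1\times\PP^1$, with coordinates $s,t$, consider the function
\[
g=\frac{s^3(t^3-1)}{(t-s^p)^3}.
\]
Its divisor is supported on the fibers $s=0,\infty$, the three lines $t=\zeta$ with $\zeta^3=1$, and the graph $t=s^p$. All its multiplicities are prime to $p$. The graph meets each of the three lines at one point, with contact of order $p$. Separate them by $p$ blow ups at each of these points, and call the result $S$.

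Over each of the three points, $g$ has order $-2j$ along the $j$-th exceptional curve $E_j$. Let $B\subset S$ be the support of the divisor of $g$, with the three curves $E_p$ left out. Then $B$ has normal crossings. Outside $B$ the form $dg/g$ is regular. So is the field $s\,\partial/\partial s$, since it kills the coordinate $(t-\zeta)/(s^p-\zeta)$ along $E_p$. Their contraction is $3$. Hence $dg/g$ has no zeros outside $B$.

Let $X_0$ be the normalization of $S$ in the field obtained by adjoining $u=g^{1/p}$, and let $D=u\,\partial/\partial u$. Then $D^p=D$. Over $S\setminus B$ the surface $X_0$ is smooth, and $D$ is regular and has no zeros. Near a point of $B$, $g$ is a monomial in suitable \'etale coordinates, because one of its exponents is prime to $p$. There $X_0$ is toric and $D$ is a torus invariant field. So $D$ lifts to the minimal resolution $\tilde X$ of $X_0$.

Let $\rho\colon\tilde X\to S$ be the projection, and put $\tilde B=\rho^{-1}(B)_{\mathrm{red}}$. On $X_0$ the pullback of $B$ is $p\Delta$, where $\Delta$ is the reduced divisor along which $D$ vanishes. By \cite{RS76}, $K_{X_0}$ is the pullback of $K_S$ plus $(p-1)\Delta$. Since the resolution is toric, it follows that
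\begin{equation}\label{log}
K_{\tilde X}+\tilde B\sim\rho^*(K_S+B).
\end{equation}

Let $G\subset S$ be the strict transform of the graph. Let $H$ and $\Phi$ be the classes of the curves $t=\mathrm{const}$ and $s=\mathrm{const}$, and put $A=G+H$. Since $G^2=-p$ and $G\cdot H=p$, the divisor $A$ is nef, and
\[
A^2=A\cdot H=p,\qquad A\cdot G=0,\qquad A\cdot\Phi=2.
\]
The divisor $K_S+B$ is linearly equivalent to the sum of $A$ and the three chains $E_1+\dots+E_{p-1}$. These chains are negative definite and orthogonal to $A$. Hence $\vol(K_S+B)=p$, and \eqref{log} gives $\vol(K_{\tilde X})\leq p^2$.

The vertical part of $\tilde B$ lies over five fibers of $s$. Each horizontal component occurs with multiplicity $p$ in the pullback of its image. Put $N=11\Phi+(3H+G)/p$. By \eqref{log}, $K_{\tilde X}-6\rho^*\Phi-\rho^*(A-N)$ is $\mathbb Q$-linearly equivalent to an effective divisor. Now $N$ is nef and $A\cdot N=25$. For $p\geq53$ we get $(A-N)^2>0$ and $(A-N)\cdot A>0$. So $A-N$ is big, and so is $K_{\tilde X}-6\rho^*\Phi$.

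Finally, the group $\mu_3$ acts on $\tilde X$ by $(s,t,u)\mapsto(\zeta s,\zeta^pt,u)$. The action commutes with $D$ and is free outside the fibers $s=0,\infty$. Let $X$ be the minimal resolution of $\tilde X/\mu_3$. An isolated fixed point of $\mu_3$ has no invariant tangent vector, so $D$ vanishes there. The action of $\mu_3\times\mu_p$ at such a point is diagonal in suitable formal coordinates. Hence the quotient and the induced vector field are again toric, and $D$ is regular on $X$.

The cover is tame. So an invariant $n$-canonical form on $\tilde X$, regarded as a form on $X$, has poles of order at most $n$, and only along the fibers $s^3=0,\infty$. Let $\alpha$ be such a form, vanishing on $3n$ times each of the fibers $s=0,\infty$ of $\tilde X$. Applying the previous remark to $s^{3n}\alpha$ and $s^{-3n}\alpha$ shows that $\alpha$ is regular on $X$. Since $K_{\tilde X}-6\rho^*\Phi$ is big, $X$ is of general type. The map $\tilde X\dashrightarrow X$ is separable of degree three, so
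\[
\vol(K_X)\leq\vol(K_{\tilde X})/3\leq p^2/3.
\]
The field $D$ descends to the minimal model of $X$. This proves Theorem~\ref{examples}(2).

\end{document}
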